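# Triangulations of the $n$-torus need $n^{n/2}$ simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avvakumov and Karasev proved that a Borsuk–Ulam property forces a simplicial set with a finite group action to have at least $2^n$ orbits of $n$-faces. They deduced that a triangulation of the torus $T^n$ has at least $2^n$ facets. We prove the bound $n^{n/2}$ for actions of torsion-free residually finite groups, and hence for the torus. We also triangulate $T^n$ with at most $(101n)^{n/2}$ facets for large $n$, so the bound is optimal up to an exponential factor. The same method shows that triangulations of $T^n$ have at least $2^{n/2}$ vertices. Up to a factor $2$, both lower bounds hold for every closed aspherical manifold.

## 1. Introduction

Throughout, $n\ge1$ and logarithms are natural. Simplicial sets are identified with their realizations and include simplicial complexes. Their *faces* are their nondegenerate simplices.

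### Previous results

Let a finite group $G$ act on an $n$-dimensional simplicial set $X$, and suppose that

* **(D)** $\sigma\cap g\sigma=\varnothing$ for every face $\sigma$ and every $g\ne1$;
* **(BU)** for some linear action of $G$ on $\mathbb R^n$, every equivariant map $X\to\mathbb R^n$ has a zero.

Generalizing a theorem of Bárány and Lovász [BL], Avvakumov and Karasev [AK1] proved that $X$ has at least $2^n$ orbits of $n$-faces. Consequently, a simplicial set with contractible closed faces and a nonzero product of $n$ classes in $H^1(\,\cdot\,;\mathbb F_2)$ has at least $2^n$ faces of dimension $n$. This is sharp for $\mathbb RP^n$, so a larger bound needs a different hypothesis.

For their main example, the torus, the best previous bounds I know of are these.

* In [AK2], Avvakumov and Karasev show that the number of $n$-faces is at least the tensor rank of the $n\times n$ determinant. By [HJK], this rank is at least $n^{n-1}/(n-1)!=e^{n-o(n)}$. They suggest that the true number of faces is superexponential.
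* For triangulated manifolds, face-number inequalities [NS, A] give roughly $\sum_i\binom ni\beta_i$ facets; see [GMP, Theorem 4.4]. For $T^n$ this is about $4^n$.
* Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [FHMNV] proved that triangulations of $T^n$, and of closed aspherical $n$-manifolds, have $\exp(\Omega(\sqrt n))$ vertices.

In the other direction, Kühnel and Lassmann [KL] triangulated $T^n$ with $2^{n+1}-1$ vertices and $(2^{n+1}-1)\,n!$ facets.

### New results

We replace (BU) by the following condition.

* **(E)** There is no equivariant map from $X$ to a free $G$-CW complex of dimension less than $n$.

Condition (BU) implies (E), because $\mathbb R^n\setminus\{0\}$ is $(n-2)$-connected.

**Theorem 1.** *Let a torsion-free residually finite group $G$ act freely and simplicially on an $n$-dimensional simplicial set $X$ satisfying (E).*

1. *If (D) holds, then $X$ has at least $n^{n/2}$ orbits of $n$-faces. Without (D), it has at least $n^{n/2}/(n+1)$.*
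2. *If there are finitely many orbits of $n$-faces, then some vertex has at least $2^{n/2}-1$ neighbours.*

**Corollary 2.** *Let $X$ be a finite simplicial set with classes $\xi_1,\dots,\xi_n\in H^1(X;\mathbb Z)$ whose product is nonzero, for instance $X\simeq T^n$. Then $X$ has at least $n^{n/2}/(n+1)$ faces of dimension $n$. If its closed faces are contractible, it has at least $n^{n/2}$. If $X$ is a simplicial complex, it also has at least $2^{n/2}$ vertices.*

Thus the bound $2^n$ of [AK1] becomes $n^{n/2}$ as soon as the mod $2$ classes lift to integral classes. For aspherical manifolds, residual finiteness is not needed.

**Theorem 3.** *The three bounds of Corollary 2, each divided by $2$, hold for finite simplicial sets homotopy equivalent to a closed aspherical $n$-manifold.*

**Theorem 4.**

1. *For large $n$, some simplicial complex homeomorphic to $T^n$ has at most $(101n)^{n/2}$ facets.*
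2. *Some simplicial complex with at most $2^{n/2+o(n)}$ vertices has the rational cohomology ring of $T^n$.*

Hence the least number of facets in a triangulation of $T^n$ is $n^{n/2}e^{O(n)}$. The least number of vertices of a complex with the rational cohomology ring of $T^n$ is $2^{n/2+o(n)}$.

Lee, Lim and Nevo [LLN, §4], working over $\mathbb Q$, conjectured that such a complex needs $2^{n+1}-1$ vertices. Theorem 4 disproves this for large $n$. It does not decide whether actual triangulations of $T^n$ need that many vertices.

### Method

We map a point $x$ of a simplex to the law of $m$ independent random vertices sampled according to its barycentric coordinates. Averaging over the sample multiplies variances by $1/m$. We then allow dependent samples for which this factor is at most $t$, and let $t$ grow from $1/m$ to $1$. A Hessian estimate shows that an essential $n$-dimensional family gains conditional entropy at rate about $n/(2t)$ or more. The complex must therefore have room for entropy $\frac n2\log m$.

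The idea of bounding the Morse indices of an entropy-regularized function by a trace comes from [FHMNV], as does the logarithmic barrier. Differentiating a monotone min–max value is Struwe's monotonicity trick [St]. The new ingredients are the conditional entropy and the moving variance constraint.

## 2. A min–max lemma

Fix $n$. A map to a CW complex is *essential* if it is not homotopic to a map into the $(n-1)$-skeleton.

Let $M$ be a smooth manifold without boundary, with a map $r$ to a CW complex. A subset of $M$ is *essential* if the restriction of $r$ to it is essential.

**Lemma 5.** *Let $\Phi:[s_0,s_1]\times M\to\mathbb R\cup\{+\infty\}$ be nonincreasing in the first variable. Suppose that $\{\Phi<\infty\}$ is open and that $\Phi$ is smooth there. Let $c,\kappa\in\mathbb R$, and assume:*

1. *The set $\{\Phi\le c+1\}$ is compact, and $\{\Phi_{s_0}\le c\}$ is essential.*
2. *If $y$ is a critical point of $\Phi_s$ with $\Phi_s(y)\le c+1$, and the Hessian at $y$ is nonpositive on some $n$-dimensional subspace, then $\partial_s\Phi_s(y)<-\kappa$.*

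*Then $\min\Phi_{s_1}\le c-\kappa(s_1-s_0)$.*

*Proof.* Embed $M$ in a bounded subset of a Euclidean space. Put $\Psi_s=\Phi_s+\ell$, where $\ell$ is linear. By Sard's theorem, for each $s$ the function $\Psi_s$ is Morse for almost every $\ell$. By Fubini's theorem, there are arbitrarily small $\ell$ such that $\Psi_s$ is Morse for almost every $s$.

Fix $0<\alpha<1/4$, and take such an $\ell$ with $|\ell|\le\alpha$ on $M$. If $\ell$ is small enough, then $\partial_s\Psi_s<-\kappa$ at every critical point of every $\Psi_s$ with index at least $n$ and value at most $c+1/2$. Indeed, counterexamples with $\ell\to0$ would by compactness have a limit violating assumption 2.

Define
$$h(s)=\inf\{a:\{\Psi_s\le a\}\text{ is essential}\}.$$
This function is nonincreasing, and $\min\Psi_s\le h(s)\le c+\alpha$.

If $\Psi_s$ is Morse, it has a critical point of index at least $n$ at level $h(s)$. Otherwise, by Morse theory [Mi, §3], a sublevel set slightly above $h(s)$ deformation retracts onto one slightly below $h(s)$ with cells of dimension less than $n$ attached. By homotopy extension and cellular approximation, attaching such cells preserves inessentiality. This contradicts the definition of $h(s)$.

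For almost every $s$, the function $\Psi_s$ is Morse and $h$ is differentiable at $s$. Fix such an $s$. Choose Morse parameters $s^{(j)}\to s$, different from $s$, and critical points $y_j$ of index at least $n$ at the levels $h(s^{(j)})$.

A subsequence of the $y_j$ converges to a critical point $y$ of $\Psi_s$ at level $h(s)$. This point is nondegenerate, so its index is at least $n$. By the implicit function theorem, the subsequence eventually lies on the smooth curve of critical points through $(s,y)$. Therefore
$$h'(s)=\partial_s\Psi_s(y)<-\kappa.$$

Since $h$ is nonincreasing, $h(s_1)\le h(s_0)+\int_{s_0}^{s_1}h'$. Hence $\min\Phi_{s_1}\le c+2\alpha-\kappa(s_1-s_0)$. Let $\alpha\to0$. ∎

## 3. The entropy inequality

Let $Y$ be a finite simplicial complex with vertex set $V$ and edge-path distance $d$, which may be infinite. The faces of the *Rips complex* $\operatorname{Rips}_R(Y)$ are the vertex sets of diameter at most $R$. We regard points of $Y$ as probability vectors on $V$.

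Fix $m\ge2$. Let $\Omega\subset V^m$ consist of the tuples whose entries lie in a common face; repetitions are allowed. For $b\in\Omega$, define its empirical distribution $e_b\in\mathbb R^V$ by
$$e_b(u)=\frac{\#\{i:b_i=u\}}m.$$
For $x\in Y$, the product measure $x^{\otimes m}$ is a probability measure on $\Omega$. Write
$$H(x)=-\sum_u x_u\log x_u,\qquad D(\nu\|\omega)=\sum_b\nu_b\log\frac{\nu_b}{\omega_b},$$
where $\omega$ need not have total mass $1$.

**Theorem 6.** *Let $0\le B<\frac n2\log m$. There is $R_0=R_0(n,m,B)$ such that the following holds for all $R\ge R_0$. Let a finite group $G$ act simplicially on $Y$, and freely on $\operatorname{Rips}_R(Y)$. Suppose that there are $G$-invariant weights $\omega:\Omega\to(0,\infty)$ with*
$$\sum_b\omega_be_b(u)\le1\quad\text{for all }u\in V,\tag{1}$$
$$D(x^{\otimes m}\|\omega)+H(x)\le B\quad\text{for all }x\in Y.\tag{2}$$
*Then the inclusion $Y/G\to\operatorname{Rips}_R(Y)/G$ is not essential.*

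*Proof.* Choose $t_1\in(1/m,1)$ and $\theta,\zeta\in(0,1)$ so that $\kappa=(1-\theta)n/2$ satisfies
$$\kappa\log(mt_1)>B+5\zeta.\tag{3}$$
Put
$$L=2B+12,\qquad c=B+4\zeta,\qquad R_0=\max\Big\{\frac L\zeta,\ \frac{8L}{\theta(1-t_1)^2}\Big\}.$$
Suppose that $R\ge R_0$ and that the inclusion is essential.

**Step 1: the function.** Let $\Delta$ be the simplex of probability measures on $\Omega$, and let $\Delta^\circ$ be its interior. For $\nu\in\Delta$, put $p=\sum_b\nu_be_b$. Let $k$ be the matrix of the metric $k(u,v)=\min\{d(u,v)/R,1\}$. Define
$$C(\nu)=p^{\mathsf T}kp,\qquad F_\varepsilon(\nu)=D(\nu\|\omega)-\sum_u(p_u+\varepsilon)\log(p_u+\varepsilon).$$

The number $F_0(\nu)$ is the relative entropy of the probability measure $\nu_be_b(u)$ on $\Omega\times V$ with respect to the measure $p_u\omega_be_b(u)$. By (1), the second measure has mass at most $1$. Hence $F_0\ge0$.

Fix $\varepsilon>0$ so small that
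$$\varepsilon|V|R^2\le1,\qquad t_1(1+\varepsilon)\le1,\qquad |F_\varepsilon-F_0|\le\zeta\ \text{ on }\Delta.$$
Define symmetric matrices, which we also view as quadratic forms on $\mathbb R^V$:
$$P=\sum_b\nu_be_be_b^{\mathsf T}-pp^{\mathsf T},\qquad Q=\operatorname{diag}(p)-pp^{\mathsf T}+\varepsilon I,\qquad A_t=tQ-P.$$
Here $P(\phi)$ is the variance of $b\mapsto\langle e_b,\phi\rangle$ under $\nu$, and $Q(\phi)=\operatorname{Var}_p\phi+\varepsilon|\phi|^2$. In particular $Q\succ0$, and $A_t\preceq I$ for $t\in[1/m,t_1]$.

For such $t$ and for $\nu\in\Delta^\circ$, put
$$J_t=-\log\det A_t-\sum_b\log\nu_b$$
if $A_t\succ0$, and $J_t=+\infty$ otherwise. Then $J_t$ is nonnegative and nonincreasing in $t$. With $\eta>0$ to be chosen in Step 3, define
$$\Phi_t=F_\varepsilon+LC+\eta J_t.$$
This function is $G$-invariant, and
$$\Phi_t\ge-\zeta+LC+\eta J_t\ge-\zeta.\tag{4}$$

**Step 2: the manifold.** If $\nu\in\Delta$ and $C(\nu)<1/2$, put
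$$w_u=p_u\max\{0,\tfrac12-(kp)_u\}.$$
The vector $w$ is nonzero, since $\sum_up_u(kp)_u=C<1/2$. If $w_u,w_v>0$, the triangle inequality gives $k(u,v)\le(kp)_u+(kp)_v<1$, so $d(u,v)<R$. Normalizing $w$ therefore defines a continuous equivariant map
$$r:\{\nu\in\Delta:C<1/2\}\to\operatorname{Rips}_R(Y).$$
It follows that $G$ acts freely on $U=\{\nu\in\Delta^\circ:C<1/2\}$. Thus $M=U/G$ is a smooth manifold with a map to $\operatorname{Rips}_R(Y)/G$.

On the set $\{(t,\nu):\Phi_t(\nu)\le c+1\}$, inequality (4) gives $C\le(B+5\zeta+1)/L<1/2$. It also bounds $J_t$, so all the $\nu_b$ and all the eigenvalues of $A_t$ are bounded away from zero. This set is therefore a compact subset of $[1/m,t_1]\times U$.

**Step 3: an essential sublevel set.** Let $x\in Y$ and $\nu=x^{\otimes m}$. Then $p=x$, and independence gives $P=\frac1m(\operatorname{diag}(x)-xx^{\mathsf T})$. Hence $A_{1/m}=\frac\varepsilon mI$. Also $C\le1/R$, and $F_0\le B$ by (2). Therefore $F_\varepsilon+LC\le B+2\zeta$.

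Put $\nu^x=(1-\tau)x^{\otimes m}+\tau\nu_*$, where $\nu_*$ is uniform on $\Omega$. Since $Y$ is compact, we can choose $\tau>0$ so small that, for every $x$,
$$A_{1/m}\succ0,\qquad C<\tfrac12,\qquad F_\varepsilon+LC\le B+3\zeta$$
along the whole segment from $x^{\otimes m}$ to $\nu^x$. Now choose $\eta$ so that $\eta J_{1/m}(\nu^x)\le\zeta$ for all $x$. Then $\Phi_{1/m}(\nu^x)\le c$.

The segments give an equivariant homotopy from $x\mapsto r(\nu^x)$ to $x\mapsto r(x^{\otimes m})$. The support of $r(x^{\otimes m})$ lies in the support of $x$. So a further linear equivariant homotopy leads to the inclusion of $Y$. Consequently $\{\Phi_{1/m}\le c\}/G$ is essential.

**Step 4: the Hessian.** Fix $(t,\nu)$ with $\Phi_t(\nu)<\infty$, so that $P\prec tQ$. For a tangent vector $\delta\in\mathbb R^\Omega$, with $\sum_b\delta_b=0$, put
$$\|\delta\|^2=\sum_b\frac{\delta_b^2}{\nu_b},\qquad \dot p=\sum_b\delta_be_b.$$
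Primes denote derivatives at $\nu$ along the line in direction $\delta$.

We have $\langle\dot p,\phi\rangle=\sum_b\delta_b\langle e_b-p,\phi\rangle$. So the Cauchy–Schwarz inequality gives
$$\langle\dot p,\phi\rangle^2\le\|\delta\|^2P(\phi).\tag{5}$$
More generally, for tangent vectors $\delta_1,\dots,\delta_n$ that are orthonormal in this norm, Bessel's inequality gives
$$\sum_{i=1}^n\dot p_i\dot p_i^{\mathsf T}\preceq P.\tag{6}$$

*The entropy term.* Put $\phi_u=\dot p_u/(p_u+\varepsilon)$ and $S=\sum_u\dot p_u^2/(p_u+\varepsilon)$. Then $\langle\dot p,\phi\rangle=S$ and $Q(\phi)\le S$. By (5), $S^2\le\|\delta\|^2\,tS$. Therefore
$$F_\varepsilon''=\|\delta\|^2-S\ge(1-t)\|\delta\|^2.\tag{7}$$

*The distance term.* Suppose that $|\phi_u|\le R$ for all $u$, and $|\phi_u-\phi_v|\le1$ on every edge. The law of total variance gives
$$Q(\phi)=P(\phi)+\sum_b\nu_b\operatorname{Var}_{e_b}\phi+\varepsilon|\phi|^2\le P(\phi)+2.$$
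Together with $P\preceq tQ$, this gives $P(\phi)\le\beta^2$, where $\beta=\sqrt{2/(1-t)}$. By (5), $|\langle\dot p,\phi\rangle|\le\beta\|\delta\|$.

Apply this first to $\phi=Rk(u,\cdot)$. It shows that $|(k\dot p)_u|\le\beta\|\delta\|/R$ for every $u$. For $\delta\ne0$, apply it next to $\phi=Rk\dot p/(2\beta\|\delta\|)$, whose entries lie in $[-\frac12,\frac12]$. We obtain $|\dot p^{\mathsf T}k\dot p|\le2\beta^2\|\delta\|^2/R$. Since $C''=2\dot p^{\mathsf T}k\dot p$,
$$|LC''|\le\frac{8L}{R(1-t)}\|\delta\|^2\le\theta(1-t)\|\delta\|^2.\tag{8}$$

*The barrier term.* The matrix $A_t$ is an affine function of $\nu$ plus $(1-t)pp^{\mathsf T}$. Hence $A_t''=2(1-t)\dot p\dot p^{\mathsf T}$. Moreover,
$$(-\log\det A_t)''=\operatorname{tr}\big((A_t^{-1/2}A_t'A_t^{-1/2})^2\big)-\operatorname{tr}(A_t^{-1}A_t''),$$
and $-\sum_b\log\nu_b$ is convex. With $W=\eta A_t^{-1}\succ0$, it follows that
$$\eta J_t''\ge-2(1-t)\,\dot p^{\mathsf T}W\dot p.\tag{9}$$

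Combining (7), (8) and (9) gives
$$\Phi_t''\ge(1-t)\big[(1-\theta)\|\delta\|^2-2\dot p^{\mathsf T}W\dot p\big].$$
Suppose that the Hessian is nonpositive on an $n$-dimensional subspace. Sum the last inequality over an orthonormal basis of that subspace, and use (6):
$$\kappa\le\sum_i\dot p_i^{\mathsf T}W\dot p_i\le\operatorname{tr}(WP)<t\operatorname{tr}(WQ)=-t\,\partial_t\Phi_t.$$

**Step 5: conclusion.** Steps 2–4 verify the hypotheses of Lemma 5 on $M$, with the parameter $s=\log t$. By that lemma and (3),
$$\min\Phi_{t_1}\le B+4\zeta-\kappa\log(mt_1)<-\zeta.$$
This contradicts (4). ∎

## 4. The lower bounds

We use a theorem of Xie and Barron [XB]. For an alphabet of $n+1$ letters, let
$$\rho_m=\min_q\max_xD(x^{\otimes m}\|q).$$
Here $x$ ranges over all probability measures on letters, and $q$ over all probability measures on words of length $m$. Their theorem states that, for fixed $n$ and $m\to\infty$,
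$$\rho_m=\frac n2\log\frac m{2\pi e}+\log\frac{\pi^{(n+1)/2}}{\Gamma(\frac{n+1}2)}+o(1).$$
Log-convexity of $\Gamma$ and Stirling's lower bound give
$$\Gamma\big(\tfrac{n+1}2\big)\ge\frac{\Gamma(\frac n2+1)}{\sqrt{(n+1)/2}}\ge\sqrt{\frac{2\pi n}{n+1}}\Big(\frac n{2e}\Big)^{n/2}\ge\sqrt\pi\Big(\frac n{2e}\Big)^{n/2}.$$
Therefore
$$\rho_m\le\frac n2\log m-\frac n2\log n+o(1).\tag{10}$$

**Proposition 7.** *There is a positive integer $R=R(n)$ with the following property. Let $Y$ be a finite pure $n$-dimensional simplicial complex. Let a finite group $G$ act on $Y$, and freely on $\operatorname{Rips}_R(Y)$. If $Y/G\to\operatorname{Rips}_R(Y)/G$ is essential, then some vertex lies in at least $n^{n/2}$ facets, and some vertex has at least $2^{n/2}-1$ neighbours.*

*Proof.* We apply Theorem 6 twice, with $m$ and $B$ depending only on $n$, and take $R$ large enough for both applications.

*Neighbours.* Let $N$ be the largest integer smaller than $2^{n/2}$. Suppose that every vertex has at most $N-1$ neighbours. Take $m=2$ and $\omega\equiv1/N$. Then (1) holds, and
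$$D(x^{\otimes2}\|\omega)+H(x)=\log N-H(x)\le\log N<\tfrac n2\log2.$$
This contradicts Theorem 6.

*Facets.* The case $n=1$ is trivial. Otherwise, let $N$ be the largest integer smaller than $n^{n/2}$, and suppose that every vertex lies in at most $N$ facets. By (10), we can choose $m$ with
$$B:=\rho_m+\log N<\tfrac n2\log m.$$

Let $q$ attain $\rho_m$; it necessarily has full support. By convexity, we may take $q$ invariant under permutations of the alphabet. It then defines a measure $q_\sigma$ on $\sigma^m$ for every facet $\sigma$. By symmetry, $\sum_bq_\sigma(b)e_b(u)=1/(n+1)$ for each $u\in\sigma$.

The weights
$$\omega=\frac{n+1}N\sum_\sigma q_\sigma$$
are positive and invariant, and they satisfy (1). If $x\in\sigma$, then
$$D(x^{\otimes m}\|\omega)+H(x)\le\rho_m+\log\frac N{n+1}+\log(n+1)=B.$$
This again contradicts Theorem 6. ∎

*Remark.* The theorem of Xie and Barron only affects the constant. Give equal total mass to each of the $\binom{m+n}n$ classes of words with fixed letter counts, spread uniformly within the class. This shows $\rho_m\le\log\binom{m+n}n$. Taking $m=n$ already yields the bound $(n/16)^{n/2}$.

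For a simplicial set $X$, let $K(X)$ be the simplicial complex whose faces are the vertex sets of the faces of $X$. There is a natural map $X\to K(X)$ that is affine on each simplex.

If a torsion-free group acts simplicially on a simplicial complex and freely on its vertices, then it acts freely on the whole complex. Indeed, the stabilizer of a face is finite. We use this for $K(X)$ and for its Rips complexes.

**Proof of Theorem 1.** We may assume that there are finitely many orbits of $n$-faces. Let $K$ be the union of the $n$-faces of $K(X)$. It is pure, locally finite and cocompact.

The complex $K$ satisfies (E). Otherwise there is an equivariant cellular map $K\to Z$, with $Z$ free and $\dim Z<n$. Then $X$ maps equivariantly to $K(X)\cup_KZ$, which is also free and of dimension less than $n$.

Take $R$ from Proposition 7. By residual finiteness, there is a normal subgroup $G'$ of finite index such that
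$$d(v,gv)>3R\quad\text{for all vertices }v\text{ of }K\text{ and all }g\in G'\setminus\{1\}.$$
Indeed, by normality it suffices to check finitely many orbit representatives $v$, and so to exclude finitely many elements $g$.

Then $Y=K/G'$ is a finite pure simplicial complex with the same vertex stars as $K$. A vertex set of diameter at most $R$ in $Y$ lifts to such a set in $K$, uniquely up to $G'$. Hence
$$\operatorname{Rips}_R(Y)=\operatorname{Rips}_R(K)/G',$$
and $G/G'$ acts freely on this complex.

The map $K/G\to\operatorname{Rips}_R(K)/G$ is essential. Otherwise, lifting the homotopy would give an equivariant map from $K$ to the $(n-1)$-skeleton of $\operatorname{Rips}_R(K)$.

Proposition 7 now gives part 2. It also gives a vertex lying in at least $n^{n/2}$ faces of $X$ of dimension $n$. Each orbit contains at most $n+1$ of these faces, and at most one if (D) holds. This proves part 1. ∎

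**Proof of Corollary 2.** Replace $X$ by its $n$-skeleton, on which the product remains nonzero. The classes define a map $X\to T^n$. Let $\widetilde X\to X$ be the pullback of the covering $\mathbb R^n\to T^n$.

The $\mathbb Z^n$-space $\widetilde X$ satisfies (E). Otherwise the classifying map $X\to T^n$ would factor up to homotopy through a complex of dimension less than $n$, and the product would vanish.

If the closed faces of $X$ are contractible, the covering is trivial over each of them, so (D) holds. If $X$ is a simplicial complex, a vertex of $\widetilde X$ and its neighbours have distinct images in $X$. Apply Theorem 1. ∎

**Proof of Theorem 3.** Let $\widetilde X$ be the universal cover, put $K=K(\widetilde X)$, and take $R$ from Proposition 7. The group $\pi_1X$ is torsion-free, and $\widetilde X$ is contractible. So there are equivariant maps
$$\widetilde X\to K\subset\operatorname{Rips}_R(K)\to\widetilde X$$
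whose composite is equivariantly homotopic to the identity. The maps and the homotopy are proper, by cocompactness.

Likewise, $\widetilde X$ is properly homotopy equivalent to an $n$-manifold without boundary. Use $\mathbb F_2$ coefficients. The fundamental class of this manifold and its dual compactly supported class give a locally finite $n$-cycle $z$ in $K$ and a finitely supported cocycle $\gamma$ on $\operatorname{Rips}_R(K)$, with $\gamma(z)=1$.

Let $S$ be the set of vertices of the simplices in the support of $\gamma$. Let $K_0$ be the subcomplex of $K$ induced on the vertices at distance at most $R$ from $S$. Let $K_1$ be induced on those at distance exactly $R$. The boundary of $z|_{K_0}$ lies in $K_1$.

Glue two copies of $K_0$ along $K_1$ to get a finite simplicial complex $Y'$. The two copies of $z|_{K_0}$ add up to a cycle $y$ in $Y'$.

Pull $\gamma$ back along the folding map $\operatorname{Rips}_R(Y')\to\operatorname{Rips}_R(K)$. The two copies of $S$ are at distance at least $2R$, so the pullback splits into two cocycles, one for each copy. Each takes the value $1$ on $y$.

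Let $Y$ be the support of $y$. It follows that $Y\to\operatorname{Rips}_R(Y)$ is nonzero on $H_n$, and hence essential. Apply Proposition 7 with the trivial group.

Folding is at most two-to-one. So some vertex of $K$ lies in at least $\frac12n^{n/2}$ faces of dimension $n$, and some vertex has at least $\frac122^{n/2}-1$ neighbours. Count as in the two preceding proofs. ∎

## 5. The constructions

Let $n$ be large, let $\mathbb B$ be the closed unit ball in $\mathbb R^n$, and write $|S|$ for the volume of a set $S$.

We use the Minkowski–Hlawka theorem [H] in the following form. Let $f\ge0$ be compactly supported and Riemann integrable, with positive integral. Then for each $v>0$ there is a lattice $\Lambda$ of covolume $v$ with
$$\sum_{\lambda\in\Lambda\setminus0}f(\lambda)<\frac2v\int f.$$

### Proof of Theorem 4(1)

Define $r$ by $|r\mathbb B|=n^2$. Choose a lattice $\Lambda$ of covolume $v=2\cdot4^nn^2$ with no nonzero vector of length at most $4r$. Take a Poisson process of intensity $1$ on $\mathbb R^n/\Lambda$, and lift it to $\mathbb R^n$.

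A maximal $(r/n)$-separated set in the torus has at most $2(8n)^n$ points. A given ball of radius $(1-1/n)r$ is empty with probability at most $e^{-n^2/4}$. So, with probability $1-o(1)$, every open ball of radius $r$ contains a point of the process.

On this event, all Delaunay cells have circumradius less than $r$. The vertices of each cell lie in distinct $\Lambda$-orbits, so almost surely all cells are simplices. Edges have length less than $2r$. Thus distinct vertices in one orbit are at edge-distance at least $3$, and the quotient is a simplicial complex homeomorphic to $T^n$.

We count the orbits of $(n+1)$-point sets having an empty circumball of radius at most $r$. By the Mecke formula and the spherical Blaschke–Petkantschin formula [SW, Corollary 3.2.3 and Theorem 7.3.1], their expected number is
$$\frac v{(n+1)!}\,(n|\mathbb B|)^{n+1}\;\mathbb E|\det U|\int_0^r s^{n^2-1}e^{-|\mathbb B|s^n}\,ds.$$
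Here $U$ has rows $(1,u_i)$, where $u_0,\dots,u_n$ are independent uniform unit vectors.

The integral is at most $(n-1)!/(n|\mathbb B|^n)$. Each row of $U$ has second-moment matrix $\operatorname{diag}(1,\frac1n,\dots,\frac1n)$, so $\mathbb E(\det U)^2=(n+1)!/n^n$. The expected number is therefore at most
$$\frac{v\,|\mathbb B|\,n^{n/2}\sqrt{(n+1)!}}{n(n+1)}\le n^{O(1)}(32\pi n)^{n/2}.$$
Since $32\pi<101$, Markov's inequality finishes the proof. ∎

### Proof of Theorem 4(2)

Fix $\rho\in(\sqrt2,2)$. It suffices to construct, for large $n$, a complex with $N=\lceil n^5\rho^n\rceil$ vertices.

**A lattice and a convex body.** Let $y,y'$ be independent uniform points of $\mathbb B$. Apply the Minkowski–Hlawka theorem to $f(\lambda)=\Pr(|y-y'-\lambda|\le\rho)$, whose integral is $\rho^n|\mathbb B|$. Take the covolume to be $v=n^2\rho^n|\mathbb B|$. Let $O$ be the open Voronoi cell of the resulting lattice $\Lambda$.

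Since $\rho>\sqrt2$, the probability that $|y-y'|>\rho$ is exponentially small. If $|y-y'|\le\rho$ and $y-y'\notin O$, then some nonzero lattice point is within distance $\rho$ of $y-y'$. Hence $\Pr(y-y'\notin O)\le3/n^2$.

Define
$$T=\Big\{y\in\mathbb B:\ |\mathbb B\cap(y+O)|\ge\Big(1-\frac1{16n}\Big)|\mathbb B|\Big\}.$$
This set is compact and symmetric, and it is convex by the Brunn–Minkowski inequality. Markov's inequality gives $|T|\ge(1-48/n)|\mathbb B|$. Any two points of $T$ lie in a common translate of $O$, so $T$ injects into $\mathbb R^n/\Lambda$.

**A random graph.** Choose $N$ independent uniform points in the torus, and let $\Pi\subset\mathbb R^n$ be their preimage. Join distinct points $u,u'\in\Pi$ when $u-u'\in O$. We claim that, with positive probability:

> $(*)$ For every $x\in\mathbb R^n$, every set of at most $2n$ points of $\Pi\cap(x+T)$, including the empty set, has a common neighbour in $\Pi\cap(x+T)$.

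Take a maximal packing of the torus by translates of $\frac1{2n^2}T$. It has $e^{O(n\log n)}$ centres. For each $x$, some lifted centre $x_0$ satisfies $x-x_0\in n^{-2}T$. Then
$$x_0+(1-n^{-2})T\subset x+T\subset x_0+2T.$$
For $u_1,\dots,u_j\in x+T$ with $j\le2n$, the set
$$S=\big(x_0+(1-n^{-2})T\big)\cap\bigcap_i(u_i+O)$$
has volume at least $(1-o(1)-\frac18)|\mathbb B|\ge\frac12|\mathbb B|$.

Each sample point has at most $3^n$ lifts in $x_0+2T$, because the lattice translates of $T$ are disjoint. So there are $e^{O(n^2)}$ choices of a centre, of at most $2n$ sample indices, and of their lifts.

Fix one such choice and condition on the chosen sample points. If $|S|\ge\frac12|\mathbb B|$, the probability that no other sample point has a lift in $S$ is at most
$$\exp\Big(-\frac{N-2n}{2n^2\rho^n}\Big)\le e^{-n^3/3}.$$
A union bound proves the claim. Fix $\Pi$ satisfying $(*)$.

**The complex.** Let $\widetilde X$ be the complex of those cliques in $\Pi$ that lie in a translate of $T$. Since $O$ injects into the torus, $X=\widetilde X/\Lambda$ is a simplicial complex with $N$ vertices. Consider the compact space
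$$E=\{(x,z)\in\mathbb R^n\times\widetilde X:\operatorname{supp}z\subset x+T\}/\Lambda.$$
The fibres of $E\to X$ are nonempty convex sets. The fibres of $E\to\mathbb R^n/\Lambda$ are the clique complexes of the graphs induced on the sets $\Pi\cap(x+T)$.

Meshulam [Me] proved that if every set of at most $2j+2$ vertices of a finite graph has a common neighbour, then the reduced rational homology of its clique complex vanishes in degrees at most $j$. By $(*)$, the fibres of the second map are therefore nonempty and rationally acyclic in degrees below $n$.

The Vietoris–Begle theorem [Sp, Theorem 6.9.15] says that a surjection of compact Hausdorff spaces with such fibres induces isomorphisms on Čech cohomology below degree $n$, and an injection in degree $n$. For $E\to X$ it gives isomorphisms in all degrees. We obtain a ring homomorphism
$$H^*(T^n;\mathbb Q)\to H^*(X;\mathbb Q)$$
that is bijective below degree $n$ and injective in degree $n$.

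Let the cocycle $\gamma$ represent the image of the top class. Consider the vectors $(\partial\sigma,\gamma(\sigma))\in C_{n-1}(X;\mathbb Q)\oplus\mathbb Q$, one for each oriented $n$-face $\sigma$. Choose a basis of their span from among them. Let $X'$ consist of the $(n-1)$-skeleton of $X$ and the chosen $n$-faces.

The space of $(n-1)$-boundaries is unchanged, so the cohomology below degree $n$ is unchanged. The span contains $(0,1)$, because $\gamma$ is nonzero on some cycle. Hence $\gamma$ maps the space of $n$-cycles of $X'$ isomorphically onto $\mathbb Q$. Thus $H^*(T^n;\mathbb Q)\to H^*(X';\mathbb Q)$ is a ring isomorphism. ∎
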